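\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\GL}{\mathrm{GL}_r}
\newcommand{\Dol}{\mathrm{Dol}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The stack of semistable Higgs bundles]{\textsc{A nonabelian Hodge diffeomorphism for the stack of semistable Higgs bundles over compact K\"ahler manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By integrating an invariant vector field on the space of $\lambda$-connections, we prove that the moduli stack of semistable $G$-Higgs bundles with vanishing Chern numbers is diffeomorphic to the stack of $G$-local systems. This holds over every compact K\"ahler manifold and for every complex reductive group $G$. For vector bundles, the induced map of coarse moduli spaces can be taken arbitrarily close to the Corlette--Simpson homeomorphism, although that homeomorphism has in general no equivariant lift.
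\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$ with a base point $x$. A Higgs bundle $(E,\bp_E,\phi)$ on $X$ consists of a holomorphic vector bundle and a holomorphic $\End E$-valued $1$-form $\phi$ with $\phi\wedge\phi=0$. It is semistable if no $\phi$-invariant coherent subsheaf has larger $\omega$-slope than $E$. We call it \emph{semiharmonic} if it is semistable and
\begin{equation}\label{chern}
c_1(E)\cdot[\omega]^{n-1}=0,\qquad ch_2(E)\cdot[\omega]^{n-2}=0,
\end{equation}
the second condition being void when $n=1$. A frame of $E$ is an isomorphism $\C^r\to E_x$. The isomorphism classes of framed semiharmonic Higgs bundles of rank $r$ form a complex space $R_{\Dol}$, on which $\GL=\mathrm{GL}(r,\C)$ acts by changing the frame. For a complex reductive group $G\subset\GL$, the framed principal $G$-Higgs bundles whose associated vector bundle is semiharmonic form a closed subspace $R_{\Dol}(G)$. Put $R_B(G)=\Hom(\pi_1(X,x),G)$ and $R_B=R_B(\GL)$. The quotient stacks
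\[
[R_{\Dol}(G)/G]\qquad\text{and}\qquad [R_B(G)/G]
\]
are the Dolbeault and the Betti moduli stacks of $X$.

The work of Hitchin (\cite{Hi}), Donaldson (\cite{Do}), Corlette (\cite{Co}) and Simpson (\cite{Si1}) identifies polystable Higgs bundles satisfying (\ref{chern}) with semisimple local systems. For projective $X$, Simpson (Theorem 2 and Corollary 3.10 in \cite{Si2}) showed that every semiharmonic Higgs bundle is an iterated extension of polystable ones, and deduced an equivalence with the category of all local systems. Nie and Zhang (\cite{NZ}) proved the extension theorem on compact K\"ahler manifolds, so the equivalence holds there too (see also \cite{De}). For later results on singular spaces, on numerically flat bundles and on parabolic sheaves, we refer to \cite{ZZZ,CDM,JL}.

The equivalence gives a bijection $R_{\Dol}\to R_B$, and one would like to compare the two sides as spaces. Simpson (Theorem 7.18 in \cite{Si4}) proved in the projective case that the induced map of coarse moduli spaces is a homeomorphism; see \cite{Fu} for moduli spaces in the K\"ahler case. The coarse spaces only see polystable objects, however, and Simpson showed by an example that the bijection $R_{\Dol}\to R_B$ is not continuous. So the known correspondence does not compare the topology of the two stacks. When $X$ is a curve and $G=\GL$, Davison (\cite{Da}) proposed that their rational Borel--Moore homology groups should still be canonically isomorphic. This was proved by Davison, Hennecart and Schlegel Mejia (\cite{DHS}) by means of cohomological Hall algebras, and Hennecart (\cite{He}) gave another approach through $\lambda$-connections. To our knowledge, it has remained unknown whether the stacks themselves are homeomorphic, even for curves. In this paper we show that they are, in all dimensions and for all reductive groups.

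All complex spaces below carry their reduced structure. A map between them is called smooth if, in local embeddings into complex manifolds, it is the restriction of a $C^\infty$ map. A diffeomorphism is a smooth map with a smooth inverse.

\begin{thm}\label{main}
Let $(X,\omega)$ be a connected compact K\"ahler manifold and $G$ a complex reductive group. There is a $G$-equivariant diffeomorphism
\[
R_{\Dol}(G)\longrightarrow \Hom(\pi_1(X,x),G).
\]
In particular, the Dolbeault and the Betti moduli stacks of $X$ are isomorphic as topological stacks.
\end{thm}

We obtain this from a more precise statement. Let $R$ be the space of framed semiharmonic $\lambda$-connections of rank $r$, with $\lambda\in\C$ varying (see Section 2). The fibres $R_\lambda$ of $\lambda:R\to\C$ include $R_0=R_{\Dol}$ and $R_1\cong R_B$. Let $M=R_B/\!/\GL$ be the character variety, embedded as a closed subset of some $\C^d$ by finitely many traces, and let $M^s\subset M$ be the open set of irreducible representations. The points of $M$ are also the isomorphism classes of harmonic bundles. Passing to the graded object gives a map $p:R\to M$, whose restriction to $R_0$ is the classical correspondence. A framed harmonic bundle determines a point of every $R_\lambda$, and these points form its twistor line.

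For a rational representation $T$ of $\GL$ and $z\in R$, let $H^i(z,T)$ be the cohomology of the associated $\lambda$-connection. This is Higgs cohomology for $\lambda=0$ and the cohomology of a local system for $\lambda=1$. Evaluation at $x$ makes $H^0(z,T)$ a subspace of $T$.

\begin{thm}\label{precise}
Fix a continuous function $\delta:M\to(0,\infty)$, an open neighbourhood $W$ of $M\setminus M^s$ and a finite dimensional rational representation $T$ of $\GL$. There is a $\GL$-equivariant diffeomorphism
\[
\Psi:R_0\times\C\longrightarrow R,\qquad \Psi_\lambda=\Psi(\cdot,\lambda):R_0\to R_\lambda,\qquad\Psi_0=\mathrm{Id},
\]
with the following properties for all $z\in R_0$ and $\lambda\in\C$.
\begin{enumerate}[\rm(1)]
\item $|p(\Psi_\lambda(z))-p(z)|<\delta(p(z))$.
\item If $p(z)\notin W$, then $\lambda\mapsto\Psi_\lambda(z)$ is the twistor line through $z$.
\item $\Psi_\lambda$ maps each fibre of $p|_{R_0}$ biholomorphically onto a fibre of $p|_{R_\lambda}$.
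\item $H^0(\Psi_\lambda(z),T)=H^0(z,T)$, and $\dim H^i(\Psi_\lambda(z),T)=\dim H^i(z,T)$ for all $i$.
\end{enumerate}
Any two maps $\Psi$ given by the construction are equivariantly isotopic over $\C$.
\end{thm}

The error $\delta$ cannot be removed: a version of Simpson's example shows that for $b_1(X)>0$ and $r\ge2$ no continuous equivariant map $R_0\to R_1$ commutes with $p$ (Proposition \ref{sharp}).

\begin{cor}\label{cor}
The topological stack $[R_{\Dol}(G)/G]$ depends only on $\pi_1(X)$ and $G$. Its cohomology and its Borel--Moore homology with arbitrary coefficients, its topological $K$-theory and its derived category of sheaves are those of $[R_B(G)/G]$. If $X$ is projective, then Simpson's coarse moduli spaces $M_{\Dol}(X,r)$ and $M_B(X,r)$ are diffeomorphic, singular points included.
\end{cor}

The proof starts from local product charts of $R\to\C$. These come from the formality argument of Goldman and Millson (\cite{GM}), which Simpson used to show that in the projective case the coarse moduli space of $\lambda$-connections is locally a product (Theorem 9.1 in \cite{Si5}). We need the charts in an equivariant form on K\"ahler manifolds, and the theorem of Nie and Zhang ensures that they cover $R$. Each chart gives a holomorphic lift of $\partial/\partial\lambda$, and we glue these lifts as in Ehresmann's theorem. The difficulty is that $R\to\C$ is not proper, even modulo $\GL$, so the glued field could send points to infinity in finite time. Our main estimate says that the lift given by a chart moves $p$ arbitrarily slowly near the centre of the chart, uniformly across all strata of non-stable objects. This bound survives the gluing, although $p$ is not differentiable.

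Section 2 collects the facts on harmonic bundles that we use and constructs the space $R$ and its charts. Section 3 contains the proofs of the results above.

\section{Preliminaries}

A $\lambda$-connection on a smooth complex vector bundle $E$ is a linear operator $\D:A^0(E)\to A^1(E)$ such that
\[
\D(fs)=(\bp f+\lambda\partial f)s+f\D s.
\]
It is flat if $\D^2=0$. A flat $0$-connection is a Higgs structure $\bp_E+\phi$. For $\lambda\ne0$, $\D$ is flat if and only if the connection $\D^{0,1}+\lambda^{-1}\D^{1,0}$ is flat. When $\lambda\neq0$ we call every flat $\lambda$-connection semiharmonic.

Given a Hermitian metric $H$, there is a unique decomposition
\[
\D=D''+\lambda D',\qquad D''=\bp_H+\phi,\qquad D'=\partial_H+\phi^*,
\]
in which $\partial_H+\bp_H$ is a unitary connection and $\phi\in A^{1,0}(\End E)$. We set
\[
\D^\star=D'-\bar\lambda D'',\qquad K(\D)=\sqrt{-1}\Lambda_\omega(\D\D^\star+\D^\star\D).
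\]
The endomorphism $K(\D)$ is self-adjoint, and $\int_X\tr K(\D)\,\omega^n=0$ if $\deg E=0$. For $a\in A^1(\End E)$ put $a^\star=(a^{1,0})^*-(a^{0,1})^*$. When $\D$ is replaced by $\D+a$, the operators $D''$, $D'$, $\D^\star$ become
\begin{equation}\label{var}
D''+c,\qquad D'+c^\star,\qquad \D^\star+a^\star,\qquad\text{where }c=\frac{a-\lambda a^\star}{1+|\lambda|^2}.
\end{equation}
Hence
\begin{equation}\label{varK}
K(\D+a)=K(\D)+\sqrt{-1}\Lambda_\omega(\D a^\star+\D^\star a+a\wedge a^\star+a^\star\wedge a).
\end{equation}

We call $\E=(E,H,D',D'')$ a harmonic bundle if $D'^2=D''^2=D'D''+D''D'=0$. These are the Hermitian flat Higgs bundles of \cite{NZ}. In this case $D_\lambda=D''+\lambda D'$ is a semiharmonic $\lambda$-connection for every $\lambda$. Bundles associated with $\E$ by rational representations of $\GL$ are again harmonic. A section killed by $D'$ and $D''$ is called parallel; it is then parallel for the unitary connection. Morphisms of harmonic bundles are parallel homomorphisms. Every harmonic bundle is an orthogonal sum of stable ones, that is, of harmonic bundles with only scalar endomorphisms.

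We use the following known results. Part (b) for $\lambda=0$ is Theorem 1.1 in \cite{NZ}. The rest is in \cite{Co}, \cite{Si1} and Sections 1 and 2 of \cite{Si2}; part (d) follows from Lemmas 2.7 and 2.8 there and elliptic regularity. For the formulation with $\lambda$-connections, see \cite{Si5,Mo}.

\begin{prop}\label{known}
\begin{enumerate}[\rm(a)]
\item If $\D$ is flat, {\rm(\ref{chern})} holds and $K(\D)=0$, then $(E,H,D',D'')$ is harmonic. For $\lambda\ne0$, such a metric exists if and only if $\D$ is semisimple, and it minimizes $\|\phi\|_{L^2}$ among all metrics. Isomorphic harmonic bundles are isometrically isomorphic.
\item A semiharmonic $\lambda$-connection has a filtration by invariant subbundles whose quotients are the operators $D_\lambda$ of harmonic bundles.
\item On a harmonic bundle,
\[
(D')^*=\sqrt{-1}[\Lambda_\omega,D''],\qquad (D'')^*=-\sqrt{-1}[\Lambda_\omega,D'].
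\]
The operators $D'$ and $D''$ have the same Laplacian $\Box$, and the Laplacian of $D_\lambda$ is $(1+|\lambda|^2)\Box$. In particular, a section killed by some $D_\lambda$ is parallel.
\item Consider a sequence of harmonic bundles of rank $r$. If either $\|\phi\|_{L^2}$ or the characteristic polynomial of $\phi$ is bounded, then a subsequence converges smoothly, up to isometries, to a harmonic bundle.
\end{enumerate}
\end{prop}

We write $\Pi$ for the projection onto $\ker\Box$, and $P=(D'')^*\mathsf G$, where $\mathsf G$ is the Green operator of $\Box$. By (c), a $1$-form is harmonic if and only if it is killed by $D'$ and $D''$. Taking adjoints, we see that $a\mapsto a^\star$ preserves the harmonic $\End E$-valued $1$-forms.

Let $\gr\D$ be the harmonic bundle which is the sum of the quotients in (b). Splitting the filtration smoothly and rescaling the summands, we get the following fact.
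\begin{equation}\label{degen}
\text{Suitable gauge transforms of $\D$ converge smoothly to $D_\lambda$ of $\gr\D$.}
\end{equation}
We identify $M$ with the set of isomorphism classes of harmonic bundles of rank $r$ through the monodromy of $D_1$.

\begin{prop}\label{limits}
Let $\lambda_j\to\lambda$. All convergence of operators below is in $C^\infty$.
\begin{enumerate}[\rm(i)]
\item Let $\D_j\cong\D_j'$ be flat $\lambda_j$-connections converging to the operators $D_\lambda$ of harmonic bundles $\E$ and $\E'$ respectively. Then $\E\cong\E'$. In particular, $\gr\D$ does not depend on the filtration.
\item If semiharmonic $\lambda_j$-connections $\D_j$ converge to a semiharmonic $\D$, then a subsequence of $\gr\D_j$ converges, up to isometries, to $\gr\D$.
\item If $m_j\to m$ in $M$, then a subsequence of the corresponding harmonic bundles converges, up to isometries, to that of $m$.
\item If flat $0$-connections $\D_j$ converge to $D''$ of a harmonic bundle, then $\D_j$ is semiharmonic for large $j$.
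\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $g_j:E\to E'$ be the isomorphisms. By elliptic estimates we may assume that, for each $k$, the maps $\wedge^kg_j/\sup|\wedge^kg_j|$ converge to a nonzero map $u_k:\wedge^kE\to\wedge^kE'$ commuting with $D_\lambda$. It is parallel. So $u_k(x)$ is nonzero and intertwines the monodromies of $D_1$.

Let $s_{j,1}\ge\dots\ge s_{j,r}>0$ be the singular values of $g_j(x)$. We may assume that the corresponding orthonormal bases converge to bases $e_i$ of $E_x$ and $e_i'$ of $E'_x$, and that all ratios $s_{j,i+1}/s_{j,i}$ converge. Let $k_1<\dots<k_{l-1}$ be the indices $i$ for which the limit is zero, and put $k_0=0$, $k_l=r$. Set
\[
N_t=\langle e_i: i>k_t\rangle,\qquad I_t=\langle e_i': i\le k_t\rangle .
\]
The map $u_{k_t}(x)$ sends $e_1\wedge\dots\wedge e_{k_t}$ to a nonzero multiple of $e'_1\wedge\dots\wedge e'_{k_t}$ and kills the other basis vectors. Thus $N_t$ and $I_t$ are subrepresentations, and $\det(E_x/N_t)\cong\det I_t$. In the same way, $u_{k_t+1}(x)$ induces an isomorphism of representations
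\[
\det(E_x/N_t)\otimes N_t/N_{t+1}\longrightarrow \det I_t\otimes I_{t+1}/I_t .
\]
Therefore $N_t/N_{t+1}\cong I_{t+1}/I_t$ for all $t$. Both monodromies are semisimple, so $\E\cong\E'$. The last assertion follows from (\ref{degen}).

(ii) For a fixed metric, the fields $\phi$ of $\D_j$ are bounded. If $\lambda_j=0$, the Higgs fields of $\D_j$ and $\gr\D_j$ have the same characteristic polynomial. If $\lambda_j\ne0$, the field $\phi$ of the graded object with the induced metric is the block diagonal part of that of $\D_j$, and passing to a harmonic metric does not increase its $L^2$ norm. By Proposition \ref{known}(d), a subsequence of $\gr\D_j$ converges to some $\E'$. By (\ref{degen}), gauge transforms of $\D_j$ then converge to $D_\lambda$ of $\E'$. Applying (\ref{degen}) to $\D$ and taking a diagonal subsequence, we find other gauge transforms of $\D_j$ which converge to $D_\lambda$ of $\gr\D$. Now use (i).

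(iii) Every compact subset of $M$ is the image of a compact subset of $R_B$ (\cite{Ne}), so a subsequence of $m_j$ lifts to a convergent sequence of representations. Let $g_{ik}(\rho)$ be the constant transition matrices of the flat bundle $E_\rho$ on a finite good cover, with partition of unity $\psi_k$. For $\rho$ near $\rho_0$, the matrices
\begin{equation}\label{triv}
\sum_k\psi_k\,g_{ik}(\rho_0)g_{ki}(\rho)
\end{equation}
define a smooth isomorphism $E_\rho\to E_{\rho_0}$ which depends holomorphically on $\rho$. So we get a convergent sequence of flat connections, and (ii) applies with $\lambda=1$.

(iv) Suppose that $\mathcal F_j$ is a saturated invariant subsheaf of positive degree, with orthogonal projection $\pi_j$. The Chern--Weil formula (\cite{Si1}) reads
\[
2\pi\deg\mathcal F_j=\int_X\big(\tr(\pi_jK(\D_j))-|\D_j\pi_j|^2\big)\frac{\omega^n}{n!}.
\]
Since $K(\D_j)\to0$, both $\deg\mathcal F_j$ and $\|\D_j\pi_j\|_{L^2}$ tend to zero. By the Gauss--Codazzi equation, the classes $c_1(\mathcal F_j)$ are then represented by closed currents of bounded mass. Being integral, they lie in a finite subset of $H^2(X,\mathbb R)$. This contradicts $0<\deg\mathcal F_j\to0$.
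\end{proof}

On a harmonic bundle we consider the equations
\begin{equation}\label{slice}
D'b=0,\qquad D''b+b\wedge b=0,\qquad b\in A^1(\End E).
\end{equation}
If they hold, then $D_\lambda+b$ is flat for all $\lambda$ at once. The next proposition is a perturbed form of the principle of two types in \cite{Si2}. In degree zero it is an analogue of a result of Buchdahl and Schumacher (\cite{BS}) on polystable vector bundles.

\begin{prop}\label{rigid}
Let $\E$ be a harmonic bundle and let $b$ solve {\rm(\ref{slice})}. If $\sup|b|$ is smaller than a constant depending only on $\E$, then for every $\lambda\in\C$ the inclusion
\[
(\ker D',D''+b)\subset(A^\bullet(E),D_\lambda+b)
\]
is a quasi-isomorphism. So the cohomology of $D_\lambda+b$ is independent of $\lambda$, and the sections killed by $D_\lambda+b$ are the parallel sections killed by $b$.
\end{prop}

\begin{proof}
The operator $D''+b$ anticommutes with $D'$. Thus $D'$ identifies the quotient complex, up to shift and sign, with $(\im D',D''+b)$. We show that this complex is acyclic. By the K\"ahler identities $P$ preserves $\im D'$, and on this space
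\[
(D''+b)P+P(D''+b)=\mathrm{Id}+bP+Pb.
\]
The operator $bP+Pb$ gains one derivative, and its norm on $L^2$ is less than $1$ when $b$ is small. So the right side is bijective on the $L^2$ closure of $\im D'$, and also on its smooth elements, which form $\im D'$. A complex with a null-homotopic automorphism is acyclic. Finally, a section killed by $D'$ is harmonic, hence parallel.
\end{proof}

Now fix $m\in M$, a harmonic bundle $\E$ representing it, and a frame $\beta$. Through $\beta$, the automorphism group $L$ of $\E$ is a subgroup of $\GL$. It is a product of general linear groups. Let $\mathcal H$ be the space of harmonic $\End E$-valued $1$-forms, and $B_\epsilon\subset\mathcal H$ the open ball of radius $\epsilon$. We work in the Sobolev space $L^2_k$ with $k>n+1$.

For small $\alpha\in\mathcal H$, the Kuranishi equation $a=\alpha-P(a\wedge a)$ has a unique small solution
\[
a(\alpha)=\sum_{q\geq1}a_q(\alpha),\qquad a_1=\alpha,\qquad a_q=-P\sum_{0<i<q}a_i\wedge a_{q-i}.
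\]
By elliptic regularity, $\alpha\mapsto a(\alpha)$ is continuous with values in $C^\infty$. Conjugation by $L$ commutes with $D'$, $D''$ and $\Lambda_\omega$, hence with $P$ and $\Pi$. So each $a_q$ is $L$-equivariant, and for small $\epsilon$ the series defines an equivariant holomorphic map on $L\cdot B_\epsilon$ with $\Pi a(\alpha)=\alpha$. Put
\[
S=\{\alpha\in L\cdot B_\epsilon: a(\alpha)\text{ solves (\ref{slice})}\}.
\]
This is a closed analytic subset of $L\cdot B_\epsilon$. A solution $b$ of (\ref{slice}) satisfies $(D'')^*b=0$, so $b=\Pi b-P(b\wedge b)$. Thus $b=a(\Pi b)$ if $b$ is small.

\begin{prop}\label{gauge}
Let $\epsilon$ be small. For every $\lambda_0\in\C$ and $\alpha_0\in S\cap B_\epsilon$ there are holomorphic maps
\[
(\lambda,b)\longmapsto g\in L^2_{k+1}(\End E),\qquad (\lambda,b)\longmapsto\alpha\in B_\epsilon,
\]
defined near $(\lambda_0,a(\alpha_0))$ in $\C\times L^2_k$ and equal to $\mathrm{Id}$ and $\alpha_0$ at that point, with the following property. If $D_\lambda+b$ is flat, then $\alpha\in S$ and
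\[
g^{-1}(D_\lambda+b)g=D_\lambda+a(\alpha).
\]
\end{prop}

\begin{proof}
Write $g=e^u$ with $\Pi u=0$, and $g^{-1}(D_\lambda+b)g=D_\lambda+b'$. We solve the equation $(D'')^*b'=0$, which is equivalent to $\Lambda_\omega D'b'=0$. Since $(D'')^*D'u=0$, its linearization in $u$ at the given point is
\[
u\longmapsto\Box u+(D'')^*[a(\alpha_0),u].
\]
For small $\epsilon$, independent of $\lambda_0$, this is an isomorphism between the kernels of $\Pi$ in $L^2_{k+1}$ and $L^2_{k-1}$. The holomorphic implicit function theorem gives $g$, and we put $\alpha=\Pi b'$.

Suppose that $D_\lambda b'+b'\wedge b'=0$, and let $\eta=D'b'$. Applying $D'$ gives $D''\eta=\eta\wedge b'-b'\wedge\eta$. From $D'\eta=0$ and $\Lambda_\omega\eta=0$ we get $(D'')^*\eta=0$. Also $\Pi\eta=0$. Hence
\[
\|\eta\|_{L^2}\le C\|D''\eta\|_{L^2}\le C'\epsilon\|\eta\|_{L^2},
\]
and $\eta=0$. So $b'$ is a small solution of (\ref{slice}), that is, $b'=a(\alpha)$.
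\end{proof}

If $b$ is smooth and $D_\lambda+b$ is flat, then $g$ is smooth by elliptic regularity.

Let $R$ be the set of isomorphism classes of quadruples $(\lambda,E,\D,\beta)$, where $\D$ is a semiharmonic $\lambda$-connection of rank $r$ and $\beta$ is a frame. Define $p:R\to M$ by $p(\lambda,E,\D,\beta)=\gr\D$. For $\Omega\subset M\times\C$, let $R_\Omega$ be its inverse image under $(p,\lambda)$. For each $m$ we choose $\epsilon$ so small that Proposition \ref{gauge} holds, that $D''+a(\alpha)$ is semiharmonic for $\alpha\in S$, and that Proposition \ref{rigid} applies to the forms induced on $\End E$ and on the associated bundle $T(E)$ by elements of $a(S\cap B_\epsilon)$. On $\End E$ we allow two different elements acting on the left and on the right. We then have a $\GL$-equivariant map
\begin{gather*}
c_m:(\GL\times_LS)\times\C\longrightarrow R,\\
([g,\alpha],\lambda)\longmapsto(\lambda,E,D_\lambda+a(\alpha),\beta g^{-1}).
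\end{gather*}

\begin{prop}\label{space}
The maps $c_m$ are injective, and they are the charts of a Hausdorff complex space structure on $R$. Moreover:
\begin{enumerate}[\rm(i)]
\item The map $p$ is continuous, and monodromy is a biholomorphism $R_1\to R_B$.
\item Two points of $R$ have the same image under $(p,\lambda)$ if and only if the closures of their orbits meet.
\item For $0<\epsilon'\le\epsilon$, every point $(m,\lambda)$ has a neighbourhood $\Omega$ such that each point of $R_\Omega$ is of the form $c_m([g,\alpha],\lambda')$ with $|\alpha|<\epsilon'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha,\alpha'\in S\cap B_\epsilon$. By Proposition \ref{rigid}, an isomorphism from $D_\lambda+a(\alpha)$ to $D_\lambda+a(\alpha')$ is an element $l\in L$ with $la(\alpha)l^{-1}=a(\alpha')$. Applying $\Pi$ gives $l\cdot\alpha=\alpha'$. So $c_m$ is injective. By (\ref{degen}) and Proposition \ref{gauge}, every $z\in R$ lies in the image of $c_{p(z)}$.

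Consider a holomorphic family of framed flat $\lambda$-connections, one member of which lies in the image of $c_m$. After a fixed isomorphism, Proposition \ref{gauge} shows that the nearby members also lie in this image, and that their coordinates are holomorphic. Thus the overlaps of the charts are open and the transition maps are holomorphic. The same proposition shows that a sequence converges in $R$ if and only if it has smoothly convergent representatives. So $p$ is continuous by Proposition \ref{limits}(ii). Monodromy is holomorphic, and its inverse is holomorphic by (\ref{triv}). This proves (i).

By (\ref{degen}), the closure of the orbit of $z$ contains the orbit of its graded object. Together with the continuity of $p$, this gives (ii).

The points described in (iii) form an open invariant set $U$. Let $(p,\lambda)(z_j)\to(m,\lambda)$. By Proposition \ref{limits}(iii), the graded objects of a subsequence of $z_j$, suitably framed, converge to $c_m([1,0],\lambda)$. So they lie in $U$ for large $j$, and then $z_j\in U$ as well. This proves (iii). Finally, two points with different images under $(p,\lambda)$ are separated by continuity, and two points with the same image lie in one chart. Hence $R$ is Hausdorff.
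\end{proof}

We take $R_0$ as the definition of the complex space $R_{\Dol}$. For projective $X$, the property of holomorphic families just used identifies $R_0$ and $R$ with the reduced analytic spaces of Simpson's framed moduli schemes (\cite{Si3,Si4,Si5}).

A \emph{lift} on an invariant open set $U\subset R$ is a smooth $\GL$-invariant vector field $v$ of type $(1,0)$ with $v(\lambda)=1$ such that, for each $\mu\in\C$, the equation
\begin{equation}\label{ode}
\dot z=\mu\,v(z)
\end{equation}
has a local solution in $U$ through every point. Here smooth means that in a local embedding of $R$, the field $v$ is the restriction of a smooth ambient field. Solutions are therefore unique and depend smoothly on $\mu$ and on the initial point. We say that $v$ has \emph{speed at most $\sigma$} if $p:R\to M\subset\C^d$ is $\sigma|\mu|$-Lipschitz along every solution.

\begin{prop}\label{glue}
Let $v_i$ be lifts on sets $U_i$, of speed at most $\sigma_i$. Let $\{\chi_i\}$ be a locally finite smooth invariant partition of unity on $R$ with $\supp\chi_i\subset U_i$. Then $v=\sum\chi_iv_i$ is a lift on $R$, and near any point $z$ it has speed at most
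\[
\sigma=\max\{\sigma_i:z\in\supp\chi_i\}.
\]
A closed subset of $R$ which is preserved by the flows of all $\mu v_i$ is preserved by the flows of all $\mu v$. If the $\sigma_i$ are bounded, the solutions of {\rm(\ref{ode})} exist for all time.
\end{prop}

\begin{proof}
Embed a small neighbourhood of $z$ as a closed subset of an open set in a complex vector space. Only the fields with $z\in\supp\chi_i$, say $v_1,\dots,v_l$, contribute there. Let $\Phi^i_t$ be the flow of $\mu v_i$, and for $y\in R$ near $z$ and small $h>0$ put
\[
Q_h(y)=\Phi^l_{h\chi_l(y)}\circ\dots\circ\Phi^1_{h\chi_1(y)}(y).
\]
Then $Q_h(y)\in R$, and
\[
Q_h(y)=y+h\mu v(y)+O(h^2),\qquad |p(Q_h(y))-p(y)|\le\sigma|\mu|h.
\]
As for Euler's method, the iterates $(Q_{t/q})^q(y)$ converge for small $t>0$, as $q\to\infty$, to the time $t$ solution of the ambient equation. So this solution stays in $R$, and in every closed set which contains $y$ and is preserved by the $\Phi^i$. The bound on the speed passes to the limit because $p$ is continuous. For negative time, replace $\mu$ by $-\mu$.

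Suppose that the $\sigma_i$ are bounded, and let $z(t)$ be a solution on a finite interval $[0,t_0)$. Then $(p,\lambda)(z(t))$ is Lipschitz, so it has a limit in $M\times\C$. By Proposition \ref{space}(iii) there is a compact set $C\subset R$ such that $z(t)\in\GL\cdot C$ for $t$ near $t_0$. Solutions starting in $C$ exist for a uniform time. By invariance, the same holds on $\GL\cdot C$. Hence $z(t)$ extends past $t_0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{precise}}

We prove Theorem \ref{precise} first and then deduce the other statements.

\begin{proof}[Proof of Theorem \ref{precise}]
On the image of $c_m$, let $v_m$ be the coordinate field $\partial/\partial\lambda$. It is a holomorphic lift. The proof has four steps.

\medskip
\paragraph{Step 1:} We show that the twistor lines define a lift $v_{\mathrm{tw}}$ of speed zero on $p^{-1}(M^s)$.

Let $\E$ be a stable harmonic bundle and $\lambda_0\in\C$. For $(\lambda,b)$ near $(\lambda_0,0)$ in $\C\times L^2_k$, consider the equation
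\begin{equation}\label{HE}
K\big(e^s(D_\lambda+b)e^{-s}\big)=0
\end{equation}
for a self-adjoint $s\in L^2_{k+1}$ with $\int_X\tr s\,\omega^n=0$. We have $(D_\lambda s)^\star=-D_\lambda^\star s$. So by (\ref{varK}) the linearization in $s$ is
\[
2\sqrt{-1}\Lambda_\omega D_{\lambda_0}D_{\lambda_0}^\star s=2(1+|\lambda_0|^2)\Box s .
\]
The kernel of $\Box$ consists of the constant scalars, and $K$ is always orthogonal to them. The implicit function theorem gives a solution $s$ of (\ref{HE}), depending smoothly on $(\lambda,b)$, with
\begin{equation}\label{sbound}
\|s\|_{L^2_{k+1}}\le C\|K(D_\lambda+b)\|_{L^2_{k-1}}.
\end{equation}
Flatness is not needed for this. If $D_\lambda+b$ is smooth and flat, then $s$ is smooth and $He^{2s}$ is a harmonic metric for $D_\lambda+b$, by Proposition \ref{known}(a).

The twistor line through a stable point $(\lambda,E,\D,\beta)$ is
\[
\mu\longmapsto(\lambda+\mu,E,\D+\mu\widetilde D',\beta),
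\]
where $\widetilde D'$ is defined by the harmonic metric of $\D$. This is an action of $\C$ on $p^{-1}(M^s)$ which commutes with $\GL$ and preserves $p$. Take $b=a(\alpha)$ in (\ref{HE}), for all small $\alpha\in\mathcal H$, and apply Proposition \ref{gauge} to $D_\lambda+b+\mu\widetilde D'$. We see that, for small $\mu$, the action is locally the restriction of an ambient map which is smooth in all variables and holomorphic in $\mu$. Its derivative at $\mu=0$ is the required lift.

\medskip
\paragraph{Step 2:} We prove the main estimate: \emph{for every $(m,\lambda_*)\in M\times\C$ and $\sigma>0$, there is a neighbourhood $\Omega$ of $(m,\lambda_*)$ such that $v_m$ is defined and has speed at most $\sigma$ on $R_\Omega$.}

By Proposition \ref{space}(iii), $v_m$ is defined on $R_\Omega$ for small $\Omega$. For a point $z=c_m(w,\lambda_0)$ of $R_\Omega$, put
\[
\nu(z)=\limsup_{\lambda\to\lambda_0}\frac{|p(c_m(w,\lambda))-p(z)|}{|\lambda-\lambda_0|}.
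\]
Since $p$ is continuous, it suffices to show that $\nu\le\sigma$ on $R_\Omega$ when $\Omega$ is small. The graded object of $z$ also lies in $R_\Omega$. It has the form $c_m(w_0,\lambda_0)$ with $w_0$ in the closure of the orbit of $w$. So $p(c_m(w,\lambda))=p(c_m(w_0,\lambda))$ for all $\lambda$, and we only need to bound $\nu$ at points coming from harmonic bundles.

Suppose that $z_j$ are such points, with $(p(z_j),\lambda_j)\to(m,\lambda_*)$ and $\nu(z_j)>\sigma$, where $\lambda_j=\lambda(z_j)$. By Proposition \ref{limits}(iii), we may assume that their harmonic bundles $\E_j=(E,H,D_j',D_j'')$ converge smoothly to the centre $\E$ of the chart. Write $D_{j,\lambda}=D_j''+\lambda D_j'$. Proposition \ref{gauge} gives $g_j\to\mathrm{Id}$ in $L^2_{k+1}$ and $\alpha_j\to0$ in $S$ such that
\[
g_j^{-1}D_{j,\lambda_j}g_j=D_{\lambda_j}+a(\alpha_j).
\]
Apart from the frame, the curve of $v_m$ through $z_j$ is $\lambda\mapsto D_\lambda+a(\alpha_j)$. Conjugating by $g_j$, we write it as
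\begin{equation}\label{curve}
D_{j,\lambda}+t\,b_j,\qquad t=\lambda-\lambda_j,\qquad b_j=g_jD'g_j^{-1}-D_j'.
\end{equation}
Here $b_j$ is a smooth $1$-form, and $\|b_j\|_{L^2}\to0$.

By Proposition \ref{rigid}, every endomorphism of $D_{\lambda_j}+a(\alpha_j)$ commutes with $D'$. Hence every endomorphism of $\E_j$ commutes with $g_jD'g_j^{-1}$, and therefore with $b_j$. So if we write $\E_j$ as an orthogonal sum of stable harmonic bundles, the whole curve (\ref{curve}) is block diagonal. This allows us to apply Step 1 to each summand.

Fix $j$. In the next computation the constants in $O(\cdot)$ may depend on $j$. Since (\ref{curve}) is flat for all $t$, we have $D_{j,\lambda_j}b_j=0$. Thus $b_j=\Pi_jb_j+D_{j,\lambda_j}u_j$, where $\Pi_j$ is the harmonic projection of $\E_j$ and $u_j$ is block diagonal. Conjugation by $e^{tu_j}$ turns (\ref{curve}) into
\begin{equation}\label{curve2}
D_{j,\lambda}+t\,\Pi_jb_j+O(|t|^2).
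\end{equation}
Both $\Pi_jb_j$ and $(\Pi_jb_j)^\star$ are killed by $D_j'$ and $D_j''$. By (\ref{varK}), the value of $K$ on (\ref{curve2}) is $O(|t|^2)$. We solve (\ref{HE}) on each summand, and (\ref{sbound}) gives $s=O(|t|^2)$. After conjugation by $e^s$ the curve still has the form (\ref{curve2}), and now $H$ is a harmonic metric for it. By (\ref{var}), the flat connection of the resulting harmonic bundle differs from $D_{j,1}$ by a $1$-form of supremum norm at most
\[
4|t|\sup_X|\Pi_jb_j|+O(|t|^2).
\]
The coordinates of $p$ are traces of the holonomy of this connection along finitely many fixed loops. Dividing by $|t|$ and letting $t\to0$, we obtain
\[
\nu(z_j)\le C_1\sup_X|\Pi_jb_j|\le C_2\|\Pi_jb_j\|_{L^2}\le C_2\|b_j\|_{L^2}.
\]
The constant $C_1$ is independent of $j$ because the connections $D_{j,1}$ converge. The constant $C_2$ is independent of $j$ because it comes from the elliptic estimate for solutions of $\Box_j\xi=0$, and the coefficients of $\Box_j$ converge. No bound on the Green operators of $\E_j$ is used. Hence $\nu(z_j)\to0$, a contradiction.

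\medskip
\paragraph{Step 3:} We construct invariant cut-off functions. Let $\Omega$ be a neighbourhood of $(m,\lambda_*)$. We claim that there is a smooth invariant function $\chi\ge0$ on $R$ which is supported over a compact subset of $\Omega$ and positive over a neighbourhood of $(m,\lambda_*)$.

Let $f_1,\dots,f_l$ be homogeneous generators of positive degree of the ring of $L$-invariant polynomials on $\mathcal H$, and let $F=\sum|f_i|^2$. Since $L$ is reductive, $F(\alpha)=0$ if and only if $0\in\overline{L\cdot\alpha}$. For every $\epsilon'>0$ there is $\eta>0$ such that
\begin{equation}\label{null}
\{F\le\eta\}\subset L\cdot B_{\epsilon'}.
\end{equation}
Otherwise, scaling down and acting by $L$, we find $\alpha_j\notin L\cdot B_{\epsilon'}$ with $|\alpha_j|\le2\epsilon'$ and $F(\alpha_j)\to0$. A limit point would be a zero of $F$ outside the open set $L\cdot B_{\epsilon'}$, which is impossible.

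Choose a compact neighbourhood $\Omega'\subset\Omega$ of $(m,\lambda_*)$ such that $R_{\Omega'}$ lies in the chart $c_m$. As $p$ is continuous and invariant, there is $\epsilon'>0$ such that $c_m([g,\alpha],\lambda)\in R_{\Omega'}$ whenever $|\alpha|<\epsilon'$ and $|\lambda-\lambda_*|<\epsilon'$. Take $\eta<\epsilon'^2$ as in (\ref{null}), and a smooth function $\psi\ge0$ on $\mathbb R$, supported in $[-\eta,\eta]$, with $\psi(0)>0$. The function
\[
\chi=\psi\big(F(\alpha)+|\lambda-\lambda_*|^2\big)
\]
on the chart vanishes outside the closed set $R_{\Omega'}$. So it extends by zero to a smooth invariant function on $R$. It is positive over a neighbourhood of $(m,\lambda_*)$ by Proposition \ref{space}(iii). This proves the claim.

The space $M\times\C$ is locally compact and $\sigma$-compact. So for any open cover of it, these functions give a locally finite smooth invariant partition of unity on $R$, subordinate to the inverse image of the cover.

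\medskip
\paragraph{Step 4:} We glue the lifts and integrate. Decreasing $\delta$, we may assume that it is $1$-Lipschitz and at most $1$. Put
\[
\sigma(m,\lambda)=\tfrac12\,\delta(m)e^{-|\lambda|}.
\]
By Step 2, each $(m,\lambda)$ with $m\notin M^s$ has an open neighbourhood $\Omega\subset W\times\C$ such that $v_m$ has speed at most $\inf_\Omega\sigma$ on $R_\Omega$. These sets and $M^s\times\C$, over which we use $v_{\mathrm{tw}}$, cover $M\times\C$. Step 3 and Proposition \ref{glue} give a lift $v=\sum\chi_iv_i$ on $R$ for which all solutions of (\ref{ode}) exist for all time.

Let $\Psi(z,\mu)$ be the value at time $1$ of the solution starting at $z\in R_0$. Then $\Psi$ is smooth and equivariant, and $\Psi(z,\mu)\in R_\mu$. Its inverse is obtained by following $-\lambda(y)v$ for time $1$ from a point $y\in R$, so it is smooth too. Thus $\Psi$ is a diffeomorphism. We check the four properties.

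Let $z(t)$ be a solution starting at $z\in R_0$, and let $e(t)=|p(z(t))-p(z)|$. By Proposition \ref{glue}, the upper derivative of $e$ is at most
\[
|\mu|\,\sigma\big(p(z(t)),t\mu\big)\le\tfrac12|\mu|\exp(-t|\mu|)\big(\delta(p(z))+e(t)\big).
\]
Gronwall's inequality gives $e(t)\le(\exp(1/2)-1)\,\delta(p(z))$, which proves (1). Over $M\setminus W$ we have $v=v_{\mathrm{tw}}$, and $p$ is constant on twistor lines. This proves (2).

The maps $\Psi_\lambda$ are equivariant homeomorphisms, so by Proposition \ref{space}(ii) they send fibres of $p$ onto fibres of $p$. The fibres are analytic sets, the fibre over $m$ being $\{F=0\}$ in the chart $c_m$. A fibre lies over $M^s$ if and only if all its stabilizers consist of scalars, and this condition is preserved. Such a fibre is a single orbit, on which an equivariant map is holomorphic. Along the trajectory of any other fibre, $v_{\mathrm{tw}}$ does not occur in $v$. The functions $\chi_i$ are continuous and invariant, hence constant on fibres, so along this trajectory they depend only on time. The fibre therefore moves by the flow of a time dependent holomorphic vector field. The same holds for the inverse map, which proves (3).

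For integers $i,q$ and a vector $\xi\in T$, consider the sets
\[
Z_{i,q}=\{z:\dim H^i(z,T)\ge q\},\qquad Z_\xi=\{z:\xi\in H^0(z,T)\}.
\]
The first is closed by semicontinuity. The second is closed and analytic: by Proposition \ref{rigid}, a point $c_m([g,\alpha],\lambda)$ lies in it if and only if $g^{-1}\xi$ is the value at $x$ of a parallel section of $T(E)$ killed by $a(\alpha)$. Both sets are preserved by the flows of $v_m$, by Proposition \ref{rigid}, and by those of $v_{\mathrm{tw}}$, by Proposition \ref{known}(c). So $\Psi$ and its inverse preserve them, by Proposition \ref{glue}. This proves (4).

Finally, let $v$ and $v'$ be two lifts obtained in this way, possibly from different data. All the local lifts involved have speed at most $1$. So Proposition \ref{glue} applies to $(1-\tau)v+\tau v'$ for $0\le\tau\le1$, and the flows of these fields give the isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
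Since $G\subset\GL$ is reductive, $\GL/G$ is affine. So $G$ is the stabilizer of a vector $\xi$ in some rational representation $T$ of $\GL$. Clearly $R_B(G)=Z_\xi\cap R_1$.

A framed $G$-Higgs bundle with associated vector bundle $E$ gives a section $s$ of $T(E)$ with $(\bp_E+\phi)s=0$ and $s(x)=\xi$. Conversely, let $E$ be semiharmonic and let $s$ be such a section. By Proposition \ref{rigid}, $s$ is parallel for the unitary connection at the centre of a chart containing $E$. So $s$ is determined by $\xi$ and takes values in the orbit of $\xi$ at every point. It therefore defines a holomorphic reduction of $E$ to $G$ containing the frame, and $\phi s=0$ says that $\phi$ takes values in the adjoint bundle of this reduction. Thus $R_{\Dol}(G)$ is the closed analytic subspace $Z_\xi\cap R_0$. By Theorem \ref{precise}(4), $\Psi_1$ restricts to a $G$-equivariant diffeomorphism $R_{\Dol}(G)\to R_B(G)$.
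\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The assertions on stacks follow from Theorem \ref{main}, since the invariants listed depend only on the underlying topological $G$-space.

Let $X$ be projective. The coarse moduli space of $\lambda$-connections is the good quotient $R/\!/\GL$. Its holomorphic functions are the invariant holomorphic functions on saturated open subsets of $R$, and its fibres over $0$ and $1$ are $M_{\Dol}(X,r)$ and $M_B(X,r)$ (\cite{Si3,Si4,Si5}). The fields $v_m$ are holomorphic and invariant, so they descend to the quotient. The field $v_{\mathrm{tw}}$ descends smoothly, because over the stable locus the quotient map is a principal $\mathrm{PGL}_r$-bundle. The functions of Step 3 are smooth functions of invariant holomorphic functions. So $v$ descends to a smooth vector field, whose flow is induced by that of $v$. Its time $1$ map is the required diffeomorphism.
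\end{proof}

We end by showing that Theorem \ref{precise} fails for $\delta=0$. The argument is adapted from the counterexample which follows Theorem 7.18 in \cite{Si4}.

\begin{prop}\label{sharp}
If $b_1(X)>0$ and $r\ge2$, there is no continuous $\GL$-equivariant map $\Theta:R_0\to R_1$ with $p\circ\Theta=p$.
\end{prop}

\begin{proof}
Let $\zeta\neq0$ be a holomorphic $1$-form, and let $z_t\in R_0$ be the trivial framed bundle with Higgs field $A_t\zeta$, where
\[
A_t=\begin{pmatrix}t&1\\0&-t\end{pmatrix}\oplus\mathrm{diag}(3,\dots,r),\qquad t\in\C.
\]
The point $z_t$ depends continuously on $t$. For small $t\ne0$ it is the sum of the pairwise distinct Higgs line bundles $(\mathcal O_X,\kappa\zeta)$, where $\kappa$ runs over the eigenvalues of $A_t$. These correspond to the characters
\[
\rho_\kappa(\gamma)=\exp\Big(-2\,\mathrm{Re}\,\kappa\int_\gamma\zeta\Big).
\]
The representation $\Theta(z_t)$ is fixed by the stabilizer of $z_t$. So it acts on the eigenlines of $A_t$, by the characters $\rho_\kappa$ in some order. Let $\rho'$ and $\rho''$ be the characters on the lines spanned by $e_1$ and $e_1-2te_2$. The $(1,2)$ entry of $\Theta(z_t)(\gamma)$ is
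\[
\frac{\rho'(\gamma)-\rho''(\gamma)}{2t}.
\]
It must converge as $t\to0$ for every $\gamma$. This forces $\{\rho',\rho''\}=\{\rho_t,\rho_{-t}\}$ for small $t$. Its absolute value is then
\[
\frac{2}{|t|}\Big|\mathrm{Re}\,t\int_\gamma\zeta\Big|+O(|t|^2),
\]
which has no limit when $\int_\gamma\zeta\ne0$.
\end{proof}

\end{document}
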